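# Three-dimensional instability of two-dimensional stochastic Navier–Stokes flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the 3D Navier–Stokes equations on a periodic box are driven by a random force independent of the vertical coordinate, the vertically constant fields form an almost surely invariant subspace. It is predicted that this subspace is strongly unstable at high Reynolds number. We prove this for the untruncated equations, with the box and the noise coefficients held fixed: in the fluctuation–dissipation scaling, the transverse Lyapunov exponent is at least $\nu^{o(1)}$ as $\nu\to0$. The result covers every sufficiently regular power-law noise that is non-degenerate on the subspace, as well as planar noises acting mainly on the largest scale. Nonlinear instability follows. The proof requires no description of typical two-dimensional turbulence.

## 1 Introduction

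This paper concerns the equations
$$d\mathbf u+(\mathbf u\cdot\nabla\mathbf u+\nabla p)\,dt=\nu\Delta\mathbf u\,dt+\sqrt\nu\,d\mathsf W,\qquad \operatorname{div}\mathbf u=0,\tag{1.1}$$
for $x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $z\in\mathbb R/L\mathbb Z$, with $L>0$ arbitrary. Let $H$ be the space of mean-zero, divergence-free $L^2$ fields, and let $H_I\subset H$ consist of those independent of $z$.

Let $\{e_n\}_{n\in\mathbb Z^2\setminus\{0\}}$ be the real Fourier basis on $\mathbb T^2$ and put $h_n=-|n|^{-1}\nabla^\perp e_n$. The noise is
$$\mathsf W_t=\sum_n\big(q_nh_nW^n_t+q_n'e_n\mathbf e_3\widetilde W^n_t\big),$$
with independent Brownian motions. We assume $q_n\asymp|n|^{-\alpha}$ for some $\alpha\ge10$, together with one of the following conditions.

* **(A)** *Non-degenerate noise on $H_I$:* $q_n'\asymp|n|^{-\alpha}$. There is no condition on the implied constants.
* **(B)** *Planar large-scale noise:* $q'_n=0$ for all $n$, $q_n=q$ for $|n|=1$, and $\sum_{|n|>1}|n|^2q_n^2\le\epsilon_0q^2$. Here $\epsilon_0>0$ is a constant depending only on $L$.

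The space $H_I$ is almost surely invariant. On it a solution is $U=(u,w)$, where $u$ solves the 2D stochastic Navier–Stokes equations and the vertical velocity $w$ is a passive scalar. Let $U_t$ be the stationary solution in $H_I$, which is unique in law. In case (B), $w=0$. The linearized equation
$$\partial_tv+U\cdot\nabla v+v\cdot\nabla U+\nabla p=\nu\Delta v,\qquad\operatorname{div}v=0\tag{1.2}$$
preserves the spaces $H_k$ of fields $v(x)e^{ikz}$, for $k\in\frac{2\pi}L\mathbb Z\setminus\{0\}$. Write $S_{s,t}$ for its solution operator on $H_k$, and set
$$\lambda_\nu(k)=\lim_{t\to\infty}\frac1t\log\|S_{0,t}\|_{L^2\to L^2},\qquad\lambda_\nu^\perp=\max_{k\ne0}\lambda_\nu(k).$$
Since viscosity damps large $k$, the number $\lambda^\perp_\nu$ is the top exponent on $H_I^\perp$, that is, the *transverse Lyapunov exponent*.

**Theorem 1.1.** *The following holds for every $k\neq0$ in case (A), and for some $k=k(L)$ in case (B). For every $\kappa>0$ there is $\nu_0>0$ such that*
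$$\nu^\kappa\le\lambda_\nu(k)\le C|\log\nu|^{1/2}\qquad\text{for all }0<\nu<\nu_0.$$
*In particular $\lambda_\nu^\perp\ge\nu^\kappa>0$. Moreover, for each nonzero $v\in H_k$, almost surely $\frac1t\log\|S_{0,t}v\|\to\lambda_\nu(k)$.*

In this scaling the velocity is of order one and the viscous rate is $\nu$. Three-dimensional perturbations therefore grow at the eddy turnover rate, up to a factor $\nu^{o(1)}$. If $\sqrt\nu$ is omitted from (1.1), rescaling gives $\lambda^\perp_\nu\ge\nu^{-1/2+\kappa}$.

**Corollary 1.2.** *Fix $\nu<\nu_0$ and $\epsilon>0$. There is $\rho>0$ with the following property. Let $v\in H_I^\perp$ be smooth, with a nonzero component in each $H_k$. Then for a deterministic sequence $\delta\to0$, with probability at least $1-\epsilon$, the strong solution of (1.1) starting from $U_0+\delta v$ exists until it reaches $L^2$-distance $\rho$ from $H_I$, and it does so by time $4|\log\delta|/\lambda^\perp_\nu$.*

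### The mechanism behind Theorem 1.1

Typical states of 2D turbulence are not understood, and they may well be stable. Three observations let us avoid them.

1. *Growth adds up.* The noise prevents the most expanded directions of consecutive time intervals from being nearly orthogonal. Joining two intervals costs only a factor $\nu^C$.
2. *Typical times cost almost nothing.* The vorticity stays bounded in $H^1$ on average, so functions of it are long-lived passive scalars. At fixed $k$, equation (1.2) is essentially a compact perturbation of scalar transport. It inherits solutions that survive for a time $\nu^{-\gamma}$.
3. *Rare times gain more.* With probability $\nu^\kappa$, the flow has amplitude of order $|\log\nu|^{1/2}$ and is close to a steady Euler flow that is unstable in three dimensions. It stays close for long enough to amplify perturbations by any prescribed power of $1/\nu$.

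### Plan for the paper

Section 2 states these observations as three propositions and deduces Theorem 1.1. Section 3 proves the first, Section 4 the second, and Sections 5–6 the third. Section 7 proves Corollary 1.2. The two deterministic instabilities we need are proved in Appendices A and B.

### Discussion

We do not construct a second stationary measure for (1.1). That would require control of solutions far from $H_I$, where global regularity is not available to us. We also leave open whether $\liminf_{\nu\to0}\lambda^\perp_\nu>0$, whether finitely many forced modes suffice, and whether $\epsilon_0$ can be removed from (B). Since $\epsilon_0$ does not depend on $\nu$, the Reynolds number of the smaller scales tends to infinity in case (B) as well.

### Relation to prior work

Bedrossian, Blumenthal and Punshon-Smith [BBPS] single out this problem as a leading example of an invariant set with complicated internal dynamics. For Lorenz 96 with damping $\epsilon$ they prove $\lambda^\perp/\epsilon\to\infty$. Coti Zelati and Hairer [CH] treat Lorenz 63. Hairer and Stacy [HS] find the limit of the exponent for a class of systems that includes Galerkin truncations of the 2D equations. All these systems are finite-dimensional, with Ornstein–Uhlenbeck dynamics on the invariant set. The idea that weak noise finds the unstable directions at logarithmic cost is central in [HS].

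For cocycles over the 2D PDE, [HPRY] uses power-law noise to move energy to low frequencies and obtains finite, negative lower bounds. The papers [PR, LLL] prove unique ergodicity of the projective process, and [PR] deduces that every deterministic vector attains the top exponent. For finite-time stability of 2D flows, and for thin boxes, see [BLNNT, CK]. We know of no earlier instability result for the stationary 2D statistics of (1.1). Other borrowed ideas are credited where they appear.

## 2 Preliminaries and outline of the proof

### 2.1 Setup, notation and preliminaries

Fix $k$, which by complex conjugation we may take positive. Constants $C,c$ may depend on $k$ and on the noise, but not on $\nu$. We take $\nu$ small and absorb constants into powers of $\nu$. Integrals over $\mathbb T^2$ are normalized, $\|\cdot\|$ is the $L^2$ norm or operator norm, and $\mathsf P$ is the Leray projector. Put
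$$\omega=\operatorname{curl}u,\qquad[U]=\|\omega\|_{H^1}+\|w\|_{H^1},$$
$$B(U,V)=\tfrac12\mathsf P\operatorname{div}(U\otimes V+V\otimes U),\qquad M_U=-2B(U,\cdot).$$
Thus (1.2) reads $\partial_tv=\nu\Delta v+M_Uv$.

**The base process.** The stationary process is ergodic and satisfies
$$\mathbf E[U]^2+\mathbf Ee^{c\|\omega\|^2}\le C,\qquad\mathbf E\sup_{0\le t\le1}\|U_t\|^m_{H^{\alpha-1}}\le\nu^{-C_m}\quad(m\ge1).\tag{2.1}$$
For $u$, see [KS, Chapters 2, 3 and 5]. The second bound follows from the moments of $\|\omega\|$ by subtracting the stochastic convolution, which lies in $H^s$ for $s<\alpha$, and applying parabolic smoothing. The same arguments apply to the linear equation for $w$.

We also use
$$\mathbf E\|u\|^{-1}\le C,\qquad\mathbf E\big(\|w\|^2\mid\omega\big)\le C,\qquad\mathbf P\Big(\sup_{0\le t\le3/\nu}\|w_t\|_\infty>C|\log\nu|^{1/2}\Big)\le\nu.\tag{2.2}$$
For the first bound (compare [KS, §5.2]), apply Itô's formula to $(\|u\|^2+\delta)^{1/2}$. Since $\|\omega\|^2\le\|u\|\|\nabla\omega\|$, the drift is at least
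$$\tfrac\nu2\Big(\sum q_n^2-\max q_n^2\Big)(\|u\|^2+\delta)^{-1/2}-\nu\|\nabla\omega\|,$$
and it has mean zero.

For the other two, condition on the path of $u$. By the maximum principle and Nash's inequality, advection–diffusion on mean-zero functions has $L^\infty$ operator norm at most $Ce^{-\nu t}$, for any divergence-free drift. So $w_t(x)$ is a centered Gaussian of variance at most $C$. A union bound over a net of mesh $\nu^C$, together with (2.1), finishes the proof.

**Smoothing.** Suppose $\epsilon\le\nu$, $\tau\le\epsilon^4$, and $\|U\|_{H^{\alpha-1}}\le3/\epsilon$ on $[s,s+\tau]$. Energy estimates show that $S=S_{s,s+\tau}$ and its adjoint satisfy $\|S\|\le2$ and
$$\|S\|_{H^i\to H^j}\le\epsilon^{-C}\tau^{(i-j)/2}\ \ (-1\le i\le j\le6),\qquad\|S-1\|_{H^{i+1}\to H^i}\le\epsilon^{-C}\sqrt\tau\ \ (i=0,1).\tag{2.3}$$

**Transverse linearization.** Write $v=(v_\parallel,v_3)e^{ikz}$. Let $\zeta=\operatorname{curl}v_\parallel$ and $\bar v=\int v_\parallel$, so that
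$$v_\parallel=\bar v+\nabla_x^\perp\Delta_x^{-1}\zeta-ik\nabla_x\Delta_x^{-1}v_3.$$
With $\mathcal D=\partial_t+u\cdot\nabla_x+ikw-\nu(\Delta_x-k^2)$, equation (1.2) becomes
$$\begin{aligned}\mathcal D\zeta&=ik\omega v_3-v_\parallel\cdot(\nabla\omega+ik\nabla^\perp w),&\mathcal Dv_3&=-v_\parallel\cdot\nabla w-ikp,\\ (\partial_t+\nu k^2)\bar v&=-ik\textstyle\int(wv_\parallel+v_3u),&(k^2-\Delta_x)p&=2\operatorname{div}_x(v_\parallel\cdot\nabla u)+2ik\,v_\parallel\cdot\nabla w.\end{aligned}\tag{2.4}$$

We regard this as the equation $\partial_tf=(\mathcal A+\mathcal N+\mathcal K_U)f$ for $f=(\zeta,v_3,\bar v)\in X_p=L^p\times L^p\times\mathbb C^2$. Here $\mathcal A$ comes from the left sides and generates contractions, $\mathcal Nf=(ik\omega v_3,0,0)$, and the remainder $\mathcal K_U$ is linear in $U$. Velocity fields correspond to the invariant subspace $\int\zeta=\int v_3=0$. Norms $\|S_{s,t}\|_{X_p}$ refer to this subspace.

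The embedding $W^{1,4/3}\subset L^4$ and Hölder's inequality give
$$\|\mathcal K_U\|_{X_{4/3}}\le C[U],\tag{2.5}$$
and $\mathcal K_U$ is compact when $U$ is smooth. In $X_2$ it maps a unit Fourier mode of frequency $n$ to a vector of norm at most $C[U]/(1+|n|)$. Writing $P_{\le N}$ for frequency truncation and HS for the Hilbert–Schmidt norm on $X_2$, we obtain
$$\|\omega\|_\infty+\|\mathcal K_UP_{\le N}\|_{HS}\le C[U]\sqrt{\log N}+\frac CN\|U\|_{H^4},\qquad\|\mathcal K_UP_{>N}\|_{X_2}\le\frac CN\|U\|_{H^4}.\tag{2.6}$$

### 2.2 The three ingredients

**Proposition 2.1** (Almost multiplicativity)**.**

*(a) $\mathbf E(\log^-\|S_{0,T}\|)^2\le((1+T)/\nu)^C$.*

*(b) If $r<s<t$ and $\epsilon\le\min\{\nu,\,s-r,\,t-s,\,(t-r)^{-1}\}$, then*
$$\mathbf P\big(\|S_{r,t}\|<\epsilon^C\|S_{r,s}\|\|S_{s,t}\|\big)\le\epsilon.$$

*(c) For each nonzero $v\in H_k$, almost surely $\frac1t\log\|S_{0,t}v\|\to\lambda_\nu(k)$.*

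By (2.1), part (b) and a union bound, for any $D\ge1$ there are a constant $C_0$ and an event $\Omega_0$, with $\mathbf P(\Omega_0^c)\le\nu^D$, on which the following bounds hold within $[0,\nu^{-1/4}]$:
$$\|U_t\|_{H^{\alpha-1}}\le\nu^{-C_0},\qquad\|\sqrt\nu\,\mathsf W_t\|_{C^3}\le\nu^{1/3},$$
$$\|S_{r,t}\|\ge\nu^C\|S_{r,s}\|\|S_{s,t}\|\quad\text{for all }r<s<t\text{ in the grid }\tau_0\mathbb Z,\quad\tau_0=\nu^{5C_0}.\tag{2.7}$$
By (a), we can fix $D$ so that $\mathbf E(\log^-\|S_{0,T}\|;\Omega_0^c)\le1$ for $T\le\nu^{-1/4}$.

Let $\omega^\circ$ and $w^\circ$ be the vertical vorticity and vertical velocity of $U-\sqrt\nu\,\mathsf W$. On $\Omega_0$,
$$\|(\partial_t+u\cdot\nabla-\nu\Delta)(\omega^\circ,w^\circ)\|_\infty\le C\nu^{1/3}(1+[U]).\tag{2.8}$$

**Proposition 2.2** (No decay)**.** *There are $\gamma\in(0,1/8)$ and an event $G\subset\Omega_0$ with $\mathbf P(G^c)\le C\nu^\gamma$, on which $\|S_{r,t}\|\ge\nu^C$ for all $0\le r\le t\le\nu^{-\gamma}$.*

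**Proposition 2.3** (Bursts)**.** *Let $k$ be as in Theorem 1.1 and let $\kappa,K>0$. Every sequence $\nu\to0$ has a subsequence along which, for some $T_\nu\in[1,|\log\nu|]$,*
$$\mathbf P\big(\|S_{0,T_\nu}\|_{X_{4/3}}\ge\nu^{-K}\big)\ge\nu^\kappa.$$

### 2.3 Proof of Theorem 1.1

The last assertion is Proposition 2.1(c). The upper bound follows from Grönwall's inequality in $X_2$, using (2.1) and (2.6) with $N=\nu^{-C}$.

For the lower bound, let $\mathsf g(t)=\mathbf E\log\|S_{0,t}\|$. Proposition 2.1(b) gives $\mathsf g(2t)\ge2\mathsf g(t)-C\log(t/\nu)$ for $t\ge1$. Iterating and using Kingman's theorem, we get the finite-time criterion
$$\lambda_\nu(k)\ge T^{-1}\big(\mathsf g(T)-C\log(T/\nu)\big),\qquad T\ge1.\tag{2.9}$$
Let $T$ be the last grid point below $\nu^{-\gamma}$, and let $\kappa<\gamma/2$. We work along a subsequence given by Proposition 2.3, with $K$ chosen below.

*Contribution of $G$.* Among the windows $[iT_\nu,(i+1)T_\nu]\subset[0,T]$, let $\mathsf N$ count those on which the $X_{4/3}$ norm of the solution operator is at least $\nu^{-K}$. On $\Omega_0$, by (2.3), each such window contains a grid interval with $\|S_{r,t}\|\ge\nu^{C-K}$. Apply Proposition 2.2 to the gaps and join the pieces using (2.7). On $G$ this gives
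$$\log\|S_{0,T}\|\ge\big((K-C')\mathsf N-C'\big)|\log\nu|,$$
with $C'$ independent of $K$. Take $K=C'+1$. By stationarity, $\mathbf E(\mathsf N;G)\ge\frac T{2T_\nu}(\nu^\kappa-C\nu^\gamma)$. So $G$ contributes at least $T\nu^\kappa/3$ to $\mathsf g(T)$.

*Contribution of $G^c$.* On $\Omega_0$, cut $[0,T]$ into maximal grid intervals on which $|\log\nu|^{1/2}\int(1+[U])$ is at most a small constant. On each of them, (2.6) shows that the solution starting from $\mathbf e_1e^{ikz}$ keeps $|\bar v|\ge1/2$. Hence (2.7) gives
$$\log^-\|S_{0,T}\|\le C|\log\nu|^{3/2}\int_0^T(1+[U])\,dt.$$
By Cauchy–Schwarz, $G^c$ contributes at least $-CT\nu^{\gamma/2}|\log\nu|^{3/2}-1$.

Now (2.9) yields $\lambda_\nu(k)\ge\nu^\kappa/4$ along the subsequence. As $\kappa$ and the original sequence were arbitrary, the theorem follows. ∎

## 3 Almost multiplicativity of the transverse cocycle

Let $\epsilon\le\nu$. Call $[s,t]$ *$\epsilon$-regular* if
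$$\epsilon\le t-s\le1/\epsilon,\qquad\sup_{[s,t]}\|U\|_{H^{\alpha-1}}\le1/\epsilon,\qquad\|S_{s,t}\|\ge e^{-1/\epsilon}.$$
This property persists when $\epsilon$ is decreased.

**Lemma 3.1.** *Let $[s,t]$ be $\epsilon$-regular, and let $\phi,\psi$ be unit vectors with $S_{s,t}\phi=\|S_{s,t}\|\psi$. Then $\|\phi\|_{H^6}+\|\psi\|_{H^6}\le\epsilon^{-C}$.*

*Proof.* Let $v_r=S_{s,r}\phi$ and $N=\|\nabla v\|/\|v\|$. The energy identity and the Dirichlet quotient inequality of [BT] read
$$\Big|\frac d{dr}\log\|v\|+\nu N^2\Big|\le\frac C\epsilon,\qquad\frac d{dr}N^2\le\frac{\|M_Uv\|^2}{2\nu\|v\|^2}\le C\epsilon^{-3}N^2.$$
The first gives $\int_s^tN^2\le\epsilon^{-C}$. The second then gives $N\le\epsilon^{-C}$ on $[t-\epsilon^4,t]$. Hence $\|v_{t-\tau}\|\le2\|v_t\|$ for some $\tau=\epsilon^{C}$, and (2.3) bounds $\psi$. The adjoint equation, run backward from $\psi$, bounds $\phi$ in the same way. ∎

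### 3.1 Perturbing the base path

Fix $t$ and write $|v|_*=\|S_{0,t}v\|/\|S_{0,t}\|$.

**Lemma 3.2.** *Let $h=h_n$ with $|n|\le1/\epsilon$, and let $v$ be $\mathcal F_0$-measurable with $\|v\|_{H^2}\le1/\epsilon$. Then*
$$\mathbf P\big([0,t]\text{ is }\epsilon\text{-regular},\ |v|_*\le\epsilon^{C},\ |M_hv|_*\ge\epsilon\big)\le\epsilon.$$

*Proof.* Let $\tau$ be a large power of $\epsilon$. We prove the statement with $\tau^3$ in place of $\epsilon^C$. The constants below do not depend on the power chosen.

If $[0,t]$ is $\epsilon$-regular, then $[\tau,t]$ is $\epsilon/2$-regular. Lemma 3.1 and (2.3) for the adjoint then show that $\|S_{0,t}\|$ and $\|S_{\tau,t}\|$ agree within a factor $2$. So the event in question is contained in
$$\mathcal B=\Big\{\sup_{[0,\tau]}\|U\|_{H^{\alpha-1}}\le\tfrac1\epsilon,\ \ \|S_{\tau,t}S_{0,\tau}v\|\le2\tau^3\|S_{\tau,t}\|,\ \ \|S_{\tau,t}M_hv\|\ge\tfrac\epsilon4\|S_{\tau,t}\|\Big\}.$$

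We now shift the noise so that $U$ changes only during $(0,\tau)$. Take a bump $\varphi\ge0$ of integral one supported in $(0,\tau/2)$. Take a cutoff $\chi$ equal to $1$ on $[0,\tau/2]$ and to $0$ from time $\tau$ on. Both are rescalings of fixed functions. For $0\le\theta\le\tau^2$, put $\mathsf h=\theta\varphi h$ and solve
$$\partial_s\rho=\nu\Delta\rho-2B(U+\mathsf h,\rho)-\chi B(\rho,\rho)-2B(U,\mathsf h),\qquad\rho_0=0.$$
Since $B(h,h)=0$, the field $U^\theta=U+\mathsf h+\chi\rho$ solves (1.1) with the additional drift
$$g=\partial_s\mathsf h-\nu\Delta\mathsf h+\chi'\rho.$$
This drift is adapted, and it is planar in case (B). Switch it off if $\|U\|_{H^{\alpha-1}}$ reaches $2/\epsilon$. In that event the shifted path is not in $\mathcal B$.

Up to that time, $\|\mathsf h\|_{H^{\alpha+2}}\le\epsilon^{-C}\tau$, and the $H^{\alpha-1}$ energy estimate gives
$$\sup\|\rho\|^2_{H^{\alpha-1}}+\int\|\rho\|_{H^\alpha}^2\le\epsilon^{-C}\tau^3,\qquad\text{hence}\qquad\nu^{-1}\int\|g\|^2_{H^\alpha}\le\epsilon^{-C}\tau.$$
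The last quantity controls the squared Cameron–Martin norm of the shift. Let $\mathcal B^\theta$ be the event that the shifted path lies in $\mathcal B$. By Girsanov's theorem and Pinsker's inequality (see [BKS, Appendix A]), $\mathbf P(\mathcal B^\theta)\ge\mathbf P(\mathcal B)-\epsilon/2$.

On $\mathcal B^\theta\cap\mathcal B^{\theta'}$, both paths have the same operator $S_{\tau,t}$. By Duhamel's formula and (2.3),
$$(S^\theta_{0,\tau}-S^{\theta'}_{0,\tau})v=\int_0^\tau S^\theta_{s,\tau}M_{U^\theta-U^{\theta'}}S^{\theta'}_{0,s}v\,ds=(\theta-\theta')M_hv+O(\epsilon^{-C}\tau^{5/2}).$$
Applying $S_{\tau,t}$ gives $|\theta-\theta'|\le\epsilon^{-C}\tau^{5/2}$. So, with $m=\lceil2/\epsilon\rceil$, the events $\mathcal B^{i\tau^2/m}$ for $1\le i\le m$ are disjoint. Hence $\mathbf P(\mathcal B)\le1/m+\epsilon/2\le\epsilon$. ∎

### 3.2 Quantitative irreducibility

A *word* is a product of operators $M_{h_n}$. The next lemma relies on the nonlocality of the pressure.

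**Lemma 3.3.** *Let $R$ be large, and let $v,\phi\in H_k$ be unit vectors with $H^6$ norms at most $R$. Some word $\mathsf M$ of length at most $5$, with frequencies at most $R^C$, satisfies $|\langle\mathsf Mv,\phi\rangle|\ge R^{-C}$.*

*Proof. Step 1.* If $\|\nabla_x\phi_\parallel\|$ is small, then $\phi$ is $L^2$-close to $\mathbf ce^{ikz}$ for a horizontal unit vector $\mathbf c$. We have
$$M_h^*(\mathbf ce^{ikz})=ik\,\mathsf P\big((h\cdot\mathbf c)\mathbf e_3e^{ikz}\big).$$
For some $h=h_n$ with $|n|=1$, the horizontal part of this field has a coefficient of size at least $c$ at frequency $\pm n$. That coefficient depends continuously on $\phi\in L^2$. So, replacing $\phi$ by $M_h^*\phi$ if necessary, we may assume
$$\|\nabla_x\phi_\parallel\|\ge c,\qquad\|\phi\|_{H^5}\le CR,$$
and look for a word of length $4$.

*Step 2.* By linearity we may use the operators $M_n$ associated with the complex modes $n^\perp e^{in\cdot x}$. Let $d\in\{(1,0),(0,1),(1,1)\}$, $l\in\mathbb Z^2$, and $n=Nd$ with $N$ a large integer. Then
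$$M_nv=-\mathsf P\big(e^{in\cdot x}(N\partial_{d^\perp}v+iN^2(v\cdot d)d^\perp)\big)=-iN^2e^{in\cdot x}\big((v\cdot d)d^\perp+r\big).$$
Here $\|r\|_{H^j}\le CN^{-1}\|v\|_{H^{j+1}}$, because $|d^\perp\cdot m|/|(m+n,k)|\le C|m|/N$ for $m\in\mathbb Z^2$. Applying $M_{l-n}$ in divergence form gives
$$\big\|N^{-3}M_{l-n}M_nv+2iT_{d,l}v\big\|_{H^j}\le C(1+|l|)^{j+2}N^{-1}\|v\|_{H^{j+2}},$$
where
$$T_{d,l}v=\mathsf P\big(d^\perp\partial_{d^\perp}(e^{il\cdot x}\,v\cdot d)\big).$$
We take $N$ to be a large power of $R$. It then suffices to find $d,d'$ and $|l|,|l'|\le R^C$ with $|\langle T_{d',l'}T_{d,l}v,\phi\rangle|\ge R^{-C}$.

*Step 3.* Put $g=v\cdot d$ and $g'=\partial_{d'^\perp}(\phi\cdot d'^\perp)$. Since $1\le C\|v_\parallel\|_{H^1}$, interpolation lets us choose $d$ with $\|g\|\ge R^{-C}$. Korn's inequality lets us choose $d'$ with $\|g'\|\ge c$. Both functions have $C^1$ norm at most $CR$. So each exceeds $R^{-C}$ in modulus on a ball of radius $R^{-C}$.

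Let $\mathsf G$ be the Green function of $k^2-\Delta_x$. Then
$$\langle T_{d',l'}T_{d,l}v,\phi\rangle=-\iint e^{il'\cdot x+il\cdot y}\,\overline{g'(x)}\,\mathsf K(x-y)\,g(y),\tag{3.1}$$
where the distribution $\mathsf K$ equals $\partial_{d'}\partial^2_{d^\perp}\mathsf G$ away from $0$.

Away from $0$ the function $\mathsf K$ is real-analytic, and $|\nabla\mathsf K|\asymp|x|^{-4}$ near $0$. Hence $\sum_{j\le J}|\nabla^j\mathsf K|\ge c$ on $\mathbb T^2\setminus\{0\}$ for some $J$, while $|\nabla^j\mathsf K|\le C_j|x|^{-3-j}$. By Taylor's theorem, the two balls contain points $x_0,y_0$ with
$$|x_0-y_0|\ge R^{-C},\qquad|\mathsf K(x_0-y_0)|\ge R^{-C}.$$

Test $\overline{g'(x)}\mathsf K(x-y)g(y)$ against a smooth bump of integral one at $(x_0,y_0)$, whose width is a sufficiently negative power of $R$. The result is at least $R^{-C}$ in modulus. Expand the bump in a Fourier series. The numbers (3.1) are bounded by $R^C(1+|l|)$, so the frequencies above a suitable $R^C$ are negligible. One of the remaining terms is at least $R^{-C}$. ∎

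**Lemma 3.4.** *Let $v$ be an $\mathcal F_0$-measurable unit vector. Outside an event of probability $\epsilon$, if $[0,t]$ is $\epsilon$-regular and $\|v\|_{H^6}\le1/\epsilon$, then $|v|_*\ge\epsilon^C$.*

*Proof.* Let $\phi$ be as in Lemma 3.1, so that $|\cdot|_*\ge|\langle\cdot,\phi\rangle|$. By Lemma 3.3, one of a deterministic list of $\epsilon^{-C}$ words satisfies $|\mathsf Mv|_*\ge\epsilon^C$.

Let $\epsilon_5$ be a much higher power of $\epsilon$, and let $\epsilon_{i-1}=\epsilon_i^C$ with $C$ from Lemma 3.2. Apply that lemma with parameter $\epsilon_i$ to the $i$-th letter of each listed word. Outside an event of probability $\epsilon$, the inequality $|v|_*\le\epsilon_1^C$ would force $|\mathsf Mv|_*<\epsilon_5$ for every listed word, a contradiction. ∎

### 3.3 Proof of Proposition 2.1

Apply Lemma 3.4 at time $s$, with a power of $\epsilon$ as parameter, to a measurable choice of the vector $\psi$ of Lemma 3.1 for $[r,s]$. Outside an event of probability $\epsilon$,
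$$[r,s]\text{ and }[s,t]\text{ are }\epsilon\text{-regular}\quad\Longrightarrow\quad\|S_{r,t}\|\ge\epsilon^C\|S_{r,s}\|\|S_{s,t}\|.\tag{3.2}$$

(a) Let $\epsilon\le\min(\nu,1/T)$, and suppose $\|U\|_{H^{\alpha-1}}\le1/\epsilon$ on $[0,T]$. On any interval of length at most $\epsilon^2$, the equation for $\bar v$ gives $\|S\|\ge1/2$. If $T>\epsilon^2$, cut $[0,T]$ into at most $2\epsilon^{-3}$ equal intervals of length between $\epsilon^2/2$ and $\epsilon^2$. Attach them one at a time, using (3.2) with parameter $\epsilon^{20}$.

By induction, each initial segment has $\|S\|\ge\exp(-\epsilon^{-4})$ and is therefore $\epsilon^{20}$-regular. With (2.1), this shows
$$\mathbf P\big(\log^-\|S_{0,T}\|>\epsilon^{-4}\big)\le\nu^{-C}\epsilon^{16},$$
which proves (a).

(b) By (a) and (2.1), both intervals are $\epsilon^C$-regular outside an event of probability $\epsilon/2$. Now use (3.2).

(c) The vector $S_{0,1}v$ lies in $H^6$, and it is nonzero by backward uniqueness. Apply Lemma 3.4 on $[1,t]$ for integer $t$, with $\epsilon=t^{-C}$. By (a) and Borel–Cantelli, $\|S_{0,t}v\|\ge t^{-C}\|S_{1,t}\|$ for all large integers $t$. The energy inequality handles the intermediate times. ∎

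## 4 Absence of transverse decay

We prove Proposition 2.2. Let $T=\nu^{-\gamma}$ and $R=\nu^{-2\gamma}$. In this section constants do not depend on $\gamma$. Define
$$G=\Omega_0\cap\Big\{\int_0^{T+1}(1+[U])^2dt\le R,\quad R^{-1}\le\|\omega_0\|\le\|\omega_0\|_{H^1}\le R\Big\}.$$
By (2.1) and (2.2), $\mathbf P(G^c)\le C\nu^\gamma$. The rest of the argument is deterministic.

*Step 1: many functions of the vorticity.* Since $\omega_0$ has mean zero and $\|\omega_0\|_{L^4}\le CR$, there is $\delta=R^{-C}$ such that both $\{\omega_0\le0\}$ and $\{\omega_0\ge\delta\}$ have measure at least $R^{-C}$. For an interval $J\subset[0,\delta]$, apply the $W^{1,1}$ Poincaré inequality to the truncation of $\omega_0$ at the endpoints of $J$. This gives
$$|J|R^{-C}\le R\,|\{\omega_0\in J\}|^{1/2}.$$
Hence there are $\lceil R^{13}\rceil$ functions $F_j$ with disjoint supports such that $\|F_j(\omega_0)\|=1$ and $\|F_j\|_{C^2}\le R^C$.

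*Step 2: these are long-lived scalars.* Fix $0\le r\le t\le T+1$. Let $F=\sum c_jF_j$ with $\sum|c_j|^2=1$, and set
$$\varphi_s=e^{-ik(s-r)w_s^\circ}F(\omega_s^\circ).$$
The chain rule and (2.8) give
$$\int_r^t\|\mathcal D\varphi\|_{L^1}ds+\sup_s\big|\|\varphi_s\|^2-1\big|\le R^C\nu^{1/3}.$$
The equation $\mathcal D\zeta=0$ contracts $L^1$ and $L^\infty$. So its solution with $\zeta_r=\varphi_r$ satisfies $\|\zeta_t-\varphi_t\|\le R^C\nu^{1/6}$. Fix $\gamma$ so small that these errors tend to zero.

We obtain a space $E$ of vectors $(\zeta,0,0)$, of dimension at least $R^{13}$, whose norms are preserved up to a factor $1+o(1)$ by the $\mathcal A$-evolution from $r$ to $t$.

*Step 3: the coupling has low effective rank.* Use the norm $(\|\zeta\|^2+R^4\|v_3\|^2+|\bar v|^2)^{1/2}$ on $X_2$. By (2.6) with $N=\nu^{-C}$,
$$\int\|\mathcal N\|\le1,\qquad\int\|\mathcal K_UP_{>N}\|=o(1),\qquad\int\|\mathcal K_UP_{\le N}\|_{HS}\le R^4.$$
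The propagator $\mathcal U$ of $\mathcal A+\mathcal N+\mathcal K_UP_{>N}$ is therefore bounded by $C$. Since $\mathcal N$ annihilates vectors $(\zeta,0,0)$, we have $\|\mathcal U_{r,t}f\|\ge\frac34\|f\|$ on $E$.

Cut $[r,t]$ into $m=\lceil R^4\rceil$ pieces, on each of which $\int\|\mathcal K_UP_{\le N}\|_{HS}\le1$. On the $j$-th piece the full propagator is $\mathcal U+\mathcal R_j$ with $\|\mathcal R_j\|_{HS}\le C$. Given a small constant $c_0$, we thus have $\|\mathcal R_j\|\le c_0/m$ on a subspace $E_j$ of codimension at most $Cm^2/c_0^2$.

We ask that the solution starting from $f\in E$ lie in $E_j$ at the start of the $j$-th piece, for every $j$, and that $\int\zeta=0$. These are at most $CR^{12}$ linear conditions, so a unit vector $f\in E$ satisfies them. By the discrete Grönwall inequality, the solution at time $t$ is within $Cc_0\le1/4$ of $\mathcal U_{r,t}f$.

Hence $\|S_{r,t}\|_{X_2}\ge R^{-2}/2$. Finally, (2.3) gives $\|S_{r,t+\tau_0}\|_{X_2}\le\nu^{-C}\|S_{r,t}\|$, and the proposition follows. ∎

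## 5 Growth near unstable steady states

Let $U_*$ be a smooth, $z$-independent, steady Euler flow, and let $\mathcal L$ be its linearized Euler operator at wavenumber $k$. For $\sigma>0$, call $U_*$ *$\sigma$-unstable* if $e^{t\mathcal L}$ has growth bound greater than $\sigma$ in $X_{4/3}$. Adding a constant to $w$ only multiplies solutions by a phase, so we tacitly subtract means.

The perturbations of $U_*$ that we will meet are not small in the norm $[\,\cdot\,]$ that controls the generator. The next lemma shows that a bound in $L^2$ of time is enough.

**Lemma 5.1.** *Let $U_*$ be $\sigma$-unstable. Let $U^j$ be $z$-independent divergence-free fields on $[0,T_j]$ with $\|\omega^j\|_\infty\le B_0$. Let $S^j$ be the corresponding solution operators, with viscosities $0\le\nu_j\to0$. Suppose there are translates $U_*^{j,s}$ of $U_*$ such that, for each fixed $\tau$ and uniformly in $s$,*
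$$\int_s^{(s+\tau)\wedge T_j}[U^j-U_*^{j,s}]^2dt\le B_0+o(1),\qquad\int_s^{(s+\tau)\wedge T_j}\|U^j-U_*^{j,s}\|^2dt\to0.$$
*Then there are $c,\tau>0$ such that $\|S^j_{0,t}\|_{X_{4/3}}\ge ce^{\sigma t}$ for all large $j$ and all $t\in[\tau,T_j]$.*

*Proof.* In this proof, $\|\cdot\|$ is the $X_{4/3}$ norm with a weight on $v_3$ so large that $\|\mathcal N\|\le\sigma/2$ for all the fields involved. Since $\mathcal K_{U_*}$ is compact, $e^{t\mathcal L}$ has essential growth bound at most $\sigma/2$. So there are $\sigma<\sigma_1<\sigma_2$ and a nonzero finite-rank spectral projector $\mathcal P$ with
$$\|e^{t\mathcal L}(1-\mathcal P)\|\le Ce^{\sigma_1t},\qquad\|e^{t\mathcal L}\mathcal Pf\|\ge ce^{\sigma_2t}\|\mathcal Pf\|.$$

Let $\mathcal P_s$ be the translated projector belonging to $U_*^{j,s}$. We claim that for $\tau$ large, then $\varkappa$ large, then $j$ large, the following holds. For all $t\in[\tau,2\tau]$ and $f'=S^j_{s,s+t}f$,
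$$\|f\|\le\varkappa\|\mathcal P_sf\|\quad\Longrightarrow\quad\|f'\|\le\tfrac\varkappa2\|\mathcal P_sf'\|\ \text{ and }\ \|\mathcal P_sf'\|\ge2e^{\sigma t}\|\mathcal P_sf\|.\tag{5.1}$$
The projectors of consecutive blocks differ by $o(1)$ in norm, so (5.1) can be iterated and proves the lemma.

It suffices to check (5.1) along sequences. After translating, assume $s=0$, $U_*^{j,0}=U_*$, $t_j\to t$, $\|f_j\|=1$ and $f_j\rightharpoonup f$, so that $\|\mathcal Pf\|\ge1/\varkappa$. By (2.5), the solutions $f_j(r)$ are bounded on $[0,t_j]$. By interpolation, $U^j\to U_*$ in $L^2_tL^4_x$. We can therefore pass to the limit in the divergence form of (1.2), and $f_j(r)\rightharpoonup e^{r\mathcal L}f$ uniformly in $r$. Since $\mathcal P$ has finite rank,
$$\lim\|\mathcal Pf_j(t_j)\|\ge ce^{\sigma_2t}\|\mathcal Pf\|.$$

By (2.5), the propagator of $\mathcal A+\mathcal N+\mathcal K_{U^j-U_*}$ over a time $r$ is bounded by
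$$\exp\big(\sigma r/2+C\sqrt{(B_0+1)r}\big)\le Ce^{\sigma r},$$
with $C$ independent of $\tau$. The remaining term $\mathcal K_{U_*}f_j(r)$ converges strongly. Duhamel's formula gives
$$\limsup\|f_j(t_j)\|\le Ce^{\sigma t}+C\int_0^te^{\sigma(t-r)}\|e^{r\mathcal L}f\|\,dr\le(C\varkappa e^{\sigma_1t}+C_\tau)\|\mathcal Pf\|.$$
Since $\sigma_2>\sigma_1$, these two bounds imply (5.1). ∎

Taking $\nu_j=0$ and $U^j$ steady shows that instability is an open condition: smooth steady flows $C^2$-close to a $\sigma$-unstable one are $\sigma/2$-unstable.

If $\omega_*$ is an eigenfunction of $\Delta$ with velocity $u_*$, then $(u_*,F(\omega_*))$ is steady for every $F$.

**Lemma 5.2.** *(a) For every $k\ne0$ and every nonconstant eigenfunction $\omega_*$, there is $F\in C_b^\infty(\mathbb R)$ such that $(u_*,F(\omega_*))$ is $\sigma$-unstable for some $\sigma>0$.*

*(b) For small $b>0$ and all sufficiently large $k$, the planar flow $(\sin x_2,-b\sin x_1,0)$ is $\sigma$-unstable for some $\sigma>0$.*

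The proofs are in Appendices A and B. In case (B) we fix $b$ and $k$ as in (b).

We also need conserved quantities to determine an eigenfunction up to finitely many choices. For first eigenspaces this is in [W].

**Lemma 5.3.** *The real eigenfunctions with a given eigenvalue and given moments $\int\omega^m$, $m\ge1$, form finitely many translation orbits.*

*Proof.* Let $\mathcal I$ be the finitely generated algebra of translation-invariant polynomials on the complexified eigenspace. Duistermaat and van der Kallen [DK] proved the following: if a trigonometric polynomial $f$ has $\int f^m=0$ for all $m\ge1$, then $0$ is not in the convex hull of its Fourier support. In that case every nonconstant invariant monomial vanishes at $f$.

So the moments have the same common zeros as all homogeneous invariants of positive degree. By Hilbert's theorem on the null cone [DeK, Chapter 2], $\mathcal I$ is integral over the algebra generated by the moments. Each generator of $\mathcal I$ therefore takes finitely many values on a level set of the moments. Finally, invariant polynomials separate the orbits of a compact group in a real representation. ∎

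## 6 Visits to unstable steady states

### 6.1 Quiet windows

A *target* is a triple $(\ell,\mathcal O,F)$ of the following kind.

* $\ell$ is an eigenvalue of $-\Delta$, with eigenprojector $\Pi$.
* $\mathcal O\subset\operatorname{Ran}\Pi$ is compact, and $F\in C_b^\infty$.
* For one $\sigma>0$, the flow $(u_*,F(\omega_*))$ is $\sigma$-unstable for all $\omega_*\in\mathcal O$.

Given $\beta,K'>0$, set
$$a=(\beta|\log\nu|)^{1/2},\qquad T_\nu=K'|\log\nu|/a,\qquad\eta=\omega-\Pi\omega,$$
and let $\theta$ be the mean-free part of $w-aF(\omega/a)$. The window $I=[t_0,t_0+T_\nu]$ is *$M$-quiet* if $\Pi\omega_{t_0}/a\in\mathcal O$ and
$$\|\eta_{t_0}\|_{H^1}^2+\sup_I\|\theta\|^2+\frac1{T_\nu}\int_I\big(\|\eta\|^2_{H^1}+\|\theta\|_{H^1}^2\big)\le M,\qquad\min\Big\{\sup_I\|\eta\|^2,\ \frac{\log a}{T_\nu}\int_I\|\eta\|^2\Big\}\le M.$$

**Lemma 6.1.** *Fix a target and $\beta,K',M$. For small $\nu$, if $\Omega_0$ occurs and $[0,T_\nu]$ is $M$-quiet, then $\|S_{0,T_\nu}\|_{X_{4/3}}\ge\nu^{-\sigma K'/2}$.*

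*Proof.* It suffices to consider a sequence of such paths with $\nu\to0$ and $\Pi\omega_0/a\to\omega_*\in\mathcal O$. Rescale by $\hat U(s)=U(s/a)/a$, for $0\le s\le K'|\log\nu|$. The viscosity becomes $\nu/a$. Quietness gives
$$\int\big(\|\hat\eta\|^2_{H^1}+\|\hat\theta\|^2_{H^1}\big)ds\le\frac{MK'}\beta,\qquad\sup_s\int_s^{s+\tau}\big(\|\hat\eta\|^2+\|\hat\theta\|^2\big)\to0\quad\text{for each }\tau,\tag{6.1}$$
with all integrals restricted to the window. The first bound is the reason for the choice of $a$.

By (2.6) applied to $\eta_0$, the norm $\|\hat\omega(0)\|_\infty$ is bounded. By (2.8) and the maximum principle, $\|\hat\omega\|_\infty$ stays bounded. Also by (2.8), each moment $\int\hat\omega^m$ changes by $o(1)$ over the window.

Since elements of $\operatorname{Ran}\Pi$ are steady, (6.1) shows that $\Pi\hat\omega$ changes by $o(1)$ on intervals of bounded length. Hence the moments of $\Pi\hat\omega(s)$ tend to those of $\omega_*$, uniformly in $s$. By Lemma 5.3 and continuity in $s$, the path $\Pi\hat\omega(s)$ stays within $o(1)$ of the translation orbit of $\omega_*$.

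Finally, $\|F(\hat\omega)-F(\Pi\hat\omega)\|_{H^i}\le C\|\hat\eta\|_{H^i}$ for $i=0,1$. So Lemma 5.1 applies and gives $\|S_{0,T_\nu}\|_{X_{4/3}}\ge c\nu^{-\sigma K'}$. ∎

**Lemma 6.2.** *Every sequence $\nu\to0$ has a subsequence for which there are finitely many targets and constants $C_1,\beta_0>0$ with the following property. For all $\beta<\beta_0$ and $K'>0$ there is $M$ such that, for small $\nu$ in the subsequence,*
$$\mathbf P\big([0,T_\nu]\text{ is }M\text{-quiet for one of the targets}\big)\ge e^{-C_1a^2}=\nu^{C_1\beta}.$$

Proposition 2.3 follows from these two lemmas by taking $K'$ large and $\beta$ small. It is essential that $C_1$ does not depend on $\beta$.

For the rest of this section we use the slow time $\nu t$, in which
$$d\omega=(\Delta\omega-\nu^{-1}u\cdot\nabla\omega)\,dt+\sum|n|q_ne_n\,dW^n.$$
The transport term drops out of every Itô computation below.

Suppose we condition on an event $A\in\mathcal F_0$ and add an adapted drift whose squared Cameron–Martin norm (its *cost*) is at most $\mathsf C$. By Girsanov's theorem and Cauchy–Schwarz, the resulting law $\tilde{\mathbf P}$ of the path satisfies
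$$\tilde{\mathbf P}(\mathcal B)^2\le e^{\mathsf C}\,\mathbf P(\mathcal B)/\mathbf P(A)\qquad\text{for all events }\mathcal B.\tag{6.2}$$
By stationarity, it suffices to find $A$ with $\mathbf P(A)\ge e^{-Ca^2}$, a drift of cost $Ca^2$, and one deterministic window that is quiet with $\tilde{\mathbf P}$-probability at least $c$.

### 6.2 Proof of Lemma 6.2 in case (A)

Write $u=\sum u_nh_n$, and for real $r$ set
$$Y_r=r\|u\|^2-\|\omega\|^2,\qquad D_r=\sum(r-|n|^2)^2u_n^2.$$
For $r$ in a bounded range, Itô's formula gives
$$dY_r=(2D_r-2rY_r+O(1))\,dt+d\mathcal M,\qquad\frac{d\langle\mathcal M\rangle}{dt}=V_r:=4\sum q_n^2(r-|n|^2)^2u_n^2\le CD_r.\tag{6.3}$$

*Step 1: the lowest accessible eigenvalue.* Let $\ell_1<\ell_2<\cdots$ be the positive eigenvalues of $-\Delta$. Let $j$ be minimal such that, for some $\delta>0$ and along some subsequence,
$$\mathbf P(Y_{\ell_{j+1}}>3\delta)=\nu^{o(1)}.$$
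Such a $j$ exists by (2.1) and (2.2). Pass to this subsequence and put $\ell=\ell_j$. By minimality, or because $Y_{\ell_1}\le0$, there is $\beta_1\in(0,1)$ such that for small $\nu$
$$\mathbf P(Y_\ell>\delta/2)\le\nu^{\beta_1}.\tag{6.4}$$

*Step 2: crossing the spectral gap.* For $\ell<r<\ell_{j+1}$, let $y=(Y_r-\delta)_+$ and $\mathsf p(r)=\mathbf E\,y^2(R+y)^{-2}$, where $R$ is a large constant. Apply (6.3) and stationarity to the function of $Y_r$ whose derivative is $y^2(R+y)^{-3}$. For large $R$, the negative part of the Itô correction is absorbed by $2D_r$. What remains is
$$\mathbf E\,y(R+y)^{-3}V_r\le C\mathsf p(r).$$

When $Y_r>0$, the modes $|n|^2\le2r$ carry at least half of $\|u\|^2$. So $V_r\ge c\,d(r)^2\|u\|^2$, where $d(r)$ is the distance from $r$ to $\{\ell,\ell_{j+1}\}$. Therefore
$$\mathsf p'(r)=2R\,\mathbf E\,y(R+y)^{-3}\|u\|^2\le C\,d(r)^{-2}\mathsf p(r).$$
Since $\mathbf P(\|u\|>a)\le Ce^{-ca^2}$, Step 1 gives $\mathsf p(\ell_{j+1}-\delta a^{-2})=\nu^{o(1)}$. Integrating in $r$, we get
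$$\mathbf P(Y_{\ell+a^{-2}}>\delta)\ge e^{-Ca^2}.$$

Take $\beta$ small, and take $M_0$ large but independent of $\beta$. By (2.1), (2.2) and (6.4), the event
$$A=\{Y_{\ell+a^{-2}}>\delta,\ \ Y_\ell\le\delta/2,\ \ \|\omega\|^2\le M_0a^2,\ \ \|w\|\le M_0\}$$
at time $0$ has probability at least $e^{-Ca^2}$. On $A$ we have $\|u\|^2\ge\delta a^2/2$ and $Y_\ell\ge-M_0$.

By Lemma 5.2(a), openness and compactness, the set
$$\{\omega_*\in\operatorname{Ran}\Pi:\ \ell\delta/8\le\|\omega_*\|^2\le2\ell M_0\}$$
is covered by the sets $\mathcal O_i$ of finitely many targets $(\ell,\mathcal O_i,F_i)$, $1\le i\le m$. These targets do not depend on $\beta$.

*Step 3: the drifts.* Let $\Lambda=\log a$ and $\omega_\sharp=\Pi\omega/a$. To the vorticity equation we add
$$f=\ell\,\Pi\omega+f_2,\qquad f_2=\Lambda\sum_{|n|^2\le\Lambda}\operatorname{sgn}(\ell-|n|^2)\langle\omega,e_n\rangle e_n.$$
Let $F$ be one of the $F_i$, and let $\chi(t)$ be smooth with $\chi(0)=0$ and $\chi=1$ for $t\ge1$. To the equation for $w$ we add the mean-free part of $\mathcal G(\omega_\sharp)$, where
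$$\mathcal G(\varphi)=a\chi'F(\varphi)+\chi F'(\varphi)f-a\chi F''(\varphi)|\nabla\varphi|^2.$$

Put $\mathcal E=\|\eta\|_{H^1}^2+\Lambda\|\eta\|^2$. Switch off both drifts at the first time $t_*$ at which $t=3$, or $\int_0^t\mathcal E=\Lambda$, or $\|u\|^2$ leaves $[\delta a^2/4,2M_0a^2]$. The cost is at most $Ca^2+\Lambda^C\le C'a^2$. By (6.2), if $\beta$ is small, events of $\mathbf P$-probability at most $\nu^{\beta_1}$ have $\tilde{\mathbf P}$-probability $o(1)$.

Below, *tight* means bounded in $\tilde{\mathbf P}$-probability as $\nu\to0$, for fixed $\beta$.

*Step 4: the vorticity stays near the eigenspace.* The drift $f$ adds $2\Lambda\sum_{|n|^2\le\Lambda}|\ell-|n|^2|\,u_n^2$ to the drift of $Y_\ell$. Since $D_\ell\ge c\|\eta\|_{H^1}^2$,
$$d(e^{2\ell t}Y_\ell)\ge e^{2\ell t}\big((D_\ell+c\,\mathcal E1_{t\le t_*}-C)\,dt+d\mathcal M\big).$$
The exponential martingale inequality absorbs the martingale into $D_\ell$, up to a tight error. We know that $Y_\ell(0)\ge-M_0$. By (6.4), $Y_\ell(3)\le\delta/2$ with $\tilde{\mathbf P}$-probability $1-o(1)$. Hence $\int_0^{t_*}\mathcal E$ is tight.

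Before $t_*$, the drift of $\|u\|^2$ is $O(1+\mathcal E)$ and its quadratic variation is $O(a^2)$. So $t_*=3$ with probability $1-o(1)$.

*Step 5: the vertical velocity follows.* Let
$$\vartheta=w+\int_0^t\!\!\int_{\mathbb T^2}\mathcal G(\omega_\sharp)-a\chi F(\omega/a).$$
For $t\ge1$, its mean-free part is $\theta$. By Itô's formula, $\vartheta$ solves the advection–diffusion equation with a noise of bounded Hilbert–Schmidt norm and with source $\mathcal G(\omega_\sharp)-\mathcal G(\omega/a)+O(1/a)$. Pointwise,
$$|\mathcal G(\omega_\sharp)-\mathcal G(\omega/a)|\le C(|\eta|+|\nabla\eta|)+Ca^{-1}\big(|\nabla\eta|^2+|\eta||f_2|\big).$$
Therefore
$$d\|\vartheta\|^2+2\|\nabla\vartheta\|^2dt\le C\big(1+\|\vartheta\|^2+(1+a^{-1}\|\vartheta\|_\infty)\mathcal E\big)dt+d\mathcal M',\qquad d\langle\mathcal M'\rangle\le C\|\vartheta\|^2dt.$$
By the last bound in (2.2), $\sup_ta^{-1}\|\vartheta\|_\infty$ is tight. Grönwall's inequality shows that $\sup_{t\le3}\|\vartheta\|^2+\int_0^3\|\nabla\vartheta\|^2$ is tight.

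*Step 6: choosing the window.* Choose its starting point $t_0$ uniformly in the slow-time interval $[1,2]$. The law of $\omega$ under $\tilde{\mathbf P}$ does not depend on which $F_i$ was used. So for some $i$, we have $\omega_\sharp(t_0)\in\mathcal O_i$ with probability at least $1/(2m)$. Use this $F_i$.

By Steps 4 and 5 and Markov's inequality in $t_0$, the two inequalities in the definition of a quiet window fail with probability at most $1/(4m)$, if $M$ is large. Hence some deterministic window is quiet with probability at least $1/(4m)$. ∎

### 6.3 Proof of Lemma 6.2 in case (B)

Here $\ell=1$ and $F=0$. By scaling we take $q=1$, and we assume $\epsilon_0\le1$. As in [M], we use that $-Y_1\asymp\|\eta\|^2$ is unaffected by forcing on $\operatorname{Ran}\Pi$.

Fix $\Phi\in C_c^\infty(\mathbb R)$ with $\Phi(s)=s^4$ for $|s|\le3$, and set $\mathcal C(\omega)=\int\Phi(\omega/\|\omega\|)$. On translates of $A_1\cos x_1+A_2\cos x_2$,
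$$\mathcal C=\frac32+\frac{3A_1^2A_2^2}{(A_1^2+A_2^2)^2}.$$
By Lemma 5.2(b) and openness, there is a nondegenerate compact interval $J\subset(\frac32,\frac94)$ such that, for every $R$, the set
$$\{\omega_*\in\operatorname{Ran}\Pi:\ \mathcal C(\omega_*)\in J,\ 1\le\|\omega_*\|\le R\}$$
defines a target. Let $J'$ be the middle third of $J$, and let
$$A=\{R_0\le\|u\|\le2R_0,\ \ \|\eta\|\le1,\ \ \mathcal C\in J'\}.$$

*Step 1: amplification.* Starting from $A$, add the drift $2\Pi\omega$ until time $\log a+2$. Stop earlier if $e^{-t}\|u\|$ leaves $[R_0/2,3R_0]$. The cost is at most $CR_0^2a^2$. By (6.3) with $r=1$,
$$\tilde{\mathbf E}\Big(\sup_{[t,t+2]}\|\eta\|^2+\int_t^{t+2}\|\eta\|_{H^1}^2\Big)\le C\qquad\text{for all }t\ge0.\tag{6.5}$$
The drift of $\|u\|^2$ is $2\|u\|^2+O(1+\|\eta\|^2)$. So, up to stopping, the largest change in $e^{-2t}\|u\|^2$ has mean at most $CR_0$.

The functional $\mathcal C$ is homogeneous of degree zero. Its $L^2$ gradient has $L^2$ norm at most $C/\|\omega\|$ and $H^1$ norm at most $C\|\omega\|_{H^1}/\|\omega\|^2$. Its Hessian is bounded by $C/\|\omega\|^2$. Since $\Delta\omega+2\Pi\omega=\omega+(\Delta-1)\eta$, the drift of $\mathcal C$ is at most $C(1+\|\eta\|^2_{H^1})e^{-t}/R_0$ in modulus. So the largest change in $\mathcal C$ has mean at most $C/R_0$.

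Fix $R_0$ large. With probability at least $3/4$, there is no early stopping and $\mathcal C$ stays a fixed distance inside $J$. By (6.5), some window starting in $[\log a,\log a+1]$ is then quiet with probability at least $1/2$.

*Step 2: $\mathbf P(A)\ge c$ for all $\nu$, if $\epsilon_0$ is small.* Suppose not, and take a sequence of noises and viscosities with $\epsilon_0\to0$ and $\mathbf P(A)\to0$. Stationarity of $Y_1$ gives $\mathbf E\|\eta\|^2_{H^1}\le C\epsilon_0$. So a subsequence of the laws of $\omega$ converges to a measure $\mathfrak n$ on $\operatorname{Ran}\Pi\cong\mathbb R^4$, which has Gaussian tails by (2.1).

Pass to the limit in the stationarity relation for $\varphi(\|\omega\|^2,\|\omega\|^4\mathcal C)$, with $\varphi\in C_c^\infty$, and then remove the cutoff. We find $\int\mathcal L_{OU}P\,d\mathfrak n=0$ for all polynomials $P$ in $A_1^2+A_2^2$ and $A_1^2A_2^2$. Here $\mathcal L_{OU}$ is the Ornstein–Uhlenbeck generator on $\mathbb R^4$.

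These are all the polynomials invariant under translations and the swap $x_1\leftrightarrow x_2$. So the average of $\mathfrak n$ over this group has the moments of the nondegenerate Gaussian invariant measure, and hence equals it. Thus $\mathfrak n$ charges the interior of the invariant set $A$, a contradiction. ∎

## 7 Nonlinear instability

We prove Corollary 1.2. Fix $\nu$ and write $\lambda=\lambda^\perp_\nu$. Two-dimensional errors might grow faster than $e^{\lambda t}$, so we damp them with a generalized coupling, as in [BKS]. Let $\Pi_0$ project onto $H_I$ in case (A), and onto its planar fields in case (B). Solve
$$\partial_tV=\nu\Delta V+M_UV-B(V,V)-\Lambda\Pi_0V,\qquad V_0=\delta v.$$
Then $U+V$ solves (1.1) with the additional drift $-\Lambda\Pi_0V$.

For large $\Lambda$, the linear part $\tilde S$ of this equation has a negative exponent on $H_I$. (In case (B), the vertical component is a decaying scalar.) On $H_I^\perp$ it agrees with (1.2). Write $|\cdot|$ for the $H^{\alpha-1}$ norm. Local well-posedness and (2.1) give a stationary sequence $K_n\ge1$, with $\mathbf E\log K_n<\infty$, such that $|V_n|\le1/K_n$ implies existence on $[n,n+1]$ and
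$$|V_{n+1}-\tilde S_{n,n+1}V_n|+\int_n^{n+1}\|V\|_{H^\alpha}^2\le K_n|V_n|^2.$$

Let $v_n=\tilde S_{0,n}v$. By Proposition 2.1(c), it grows at rate $\lambda$. So $v$ has a nonzero component in the finite-dimensional top Oseledets space. The multiplicative ergodic theorem for compact injective cocycles [LL] then provides a stationary sequence $C_n<\infty$, independent of $v$, with the following property. Almost surely, for all large $n$ and $0\le i\le m\le n$,
$$K_i\le C_ne^{\lambda(n-i)/8},\qquad|\tilde S_{i,m}|\le C_ne^{\lambda(m-i)+\lambda(n-i)/8},\qquad|v_i|\le C_ne^{-3\lambda(n-i)/4}\|v_{n-1}\|.$$

Let $n=n(\delta)$ be the first integer with $\delta\|v_n\|\ge2\rho$. Suppose that $C_n\le\bar C$ and that $\rho$ is small in terms of $\bar C$. Induction on $m$, in the manner of [GS], gives
$$|V_m-\delta v_m|\le C\rho^2\sum_{i<m}e^{\lambda(m-i)-5\lambda(n-i)/4}\le C\rho^2e^{-5\lambda(n-m)/4}\qquad(m\le n).$$
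Hence $\operatorname{dist}(U_n+V_n,H_I)\ge\rho$, and the drift has cost at most $C\rho^2$. Stop the drift when its cost reaches this bound. As in Lemma 3.2, removing it then changes probabilities by at most $C\rho$.

It remains to choose $\delta$. Let $|\log\delta|$ range over $[\lambda N/2,\lambda N]$. With probability tending to one as $N\to\infty$, all the corresponding $n(\delta)$ lie in $[N/4,2N]$. The set of values of $|\log\delta|$ with $C_{n(\delta)}>\bar C$ then has measure at most
$$\sum_{n\le2N}1_{C_n>\bar C}\log^+\|\tilde S_{n-1,n}\|.$$
For large $\bar C$, this sum has mean at most $\epsilon\lambda N/8$. By Fubini's theorem, for each large $N$ some deterministic $\delta$ in this range has failure probability at most $\epsilon/2$. Finally, take $\rho$ so small that $C\rho\le\epsilon/2$. ∎

## Appendix A. Kelvin–Helmholtz instability along a level curve

We prove Lemma 5.2(a). It suffices to find $F$ for which the parallel flow $(0,F(\omega_*))$ is unstable. Indeed, openness then applies to $(u_*/R,F(\omega_*))$ for large $R$, and we multiply by $R$.

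For a parallel flow $(0,w)$ and $\operatorname{Im}c>0$, a nonzero solution of
$$-\operatorname{div}(\mathsf a\nabla p)+k^2\mathsf ap=0,\qquad\mathsf a=\Big(\frac{1-c}{w-c}\Big)^2,\tag{A.1}$$
gives a smooth eigenfunction of $\mathcal L$ with eigenvalue $-ikc$. Its horizontal part is $v_\parallel=-\nabla p/(ik(w-c))$.

Let $h$ be a regular value of $\omega_*$ near its maximum, so that $D=\{\omega_*>h\}$ has small area. Let $w^\epsilon=\tanh((\omega_*-h)/\epsilon)$, and let $w^0=\pm1$ be its limit. Denote the corresponding operators in (A.1) by $\mathcal T^\epsilon(c):H^1\to H^{-1}$.

**The vortex sheet.** Let $\Lambda_+$ and $\Lambda_-$ be the Dirichlet-to-Neumann maps of $k^2-\Delta$ in $D$ and in its complement. They are positive and have the same principal symbol. So $\Lambda_-^{-1}\Lambda_+$ is a compact perturbation of the identity, self-adjoint for the form of $\Lambda_-$.

We have $\langle\Lambda_+1,1\rangle\le k^2|D|$. The embedding $H^1\subset L^4$ gives $\langle\Lambda_-1,1\rangle+k^2|D|\ge C^{-1}|D|^{1/2}$. So for small $|D|$ there is an isolated eigenvalue $m\in(0,1)$.

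Write $m=\tan^2(\vartheta/2)$ with $0<\vartheta<\pi/2$, and set $c_0=e^{i\vartheta}$. At $c=c_0$, the coefficient $\mathsf a^0$ equals $1$ in $D$ and $-m$ outside. Split $H^1$ into functions vanishing on $\partial D$ and piecewise solutions of $(k^2-\Delta)p=0$. This shows that $\mathcal T^0(c_0)$ is Fredholm and has a kernel element $p_0\ne0$. It also shows that $\mathcal T^0(c)$ is injective for nearby $c\ne c_0$.

**Smoothing the sheet.** At $c=c_0$, as $w$ runs from $-1$ to $1$, the argument of $\mathsf a$ decreases from $\pi$ to $0$ with nonzero speed. Hence $|\mathsf a^\epsilon-\mathsf a^0|\le C\operatorname{Im}\mathsf a^\epsilon$, and so
$$\|(\mathcal T^\epsilon-\mathcal T^0)(c_0)p\|_{H^{-1}}^2\le C\operatorname{Im}\langle\mathcal T^\epsilon(c_0)p,p\rangle.$$
Together with the Fredholm property, this gives
$$\|p\|_{H^1}\le C\big(\|\mathcal T^\epsilon(c)p\|_{H^{-1}}+\|p\|\big),$$
uniformly in $\epsilon$. The estimate holds first at $c=c_0$, and then on a small disc about $c_0$.

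By weak compactness and the injectivity of $\mathcal T^0(c)$, the operators $\mathcal T^\epsilon(c)$ are uniformly bounded below on the boundary circle for small $\epsilon$. They are scalar elliptic operators of index zero. If they were injective on the whole disc, the maximum principle would bound $\mathcal T^\epsilon(c_0)^{-1}$ uniformly. This contradicts $\mathcal T^\epsilon(c_0)p_0\to0$. So (A.1) has a nonzero solution for small $\epsilon$. ∎

## Appendix B. Elliptical instability of a cellular flow

We prove Lemma 5.2(b). The short-wave instability of elliptical streamlines is classical [Ba, FV], and its reduction to a second-order equation goes back to [BHL]. We need an eigenvalue at fixed $k$, so we include a proof.

### B.1 The amplitude equation

Let
$$\psi=\cos x_2+b\cos x_1,\qquad u=\nabla^\perp\psi,\qquad\omega=-\psi,\qquad\Omega=\omega\mathbf e_3,\qquad A=Du.$$
In the norm $(bX_1^2+X_2^2)^{1/2}$, the tangent flow of $u$ grows at most like $e^{\sqrt b|t|}$.

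Let $\Phi_t$ be the flow $\dot x=u$, $\dot\xi=-A^T\xi$ on $\mathbb T^2\times S^2$, where $\xi\in\mathbb R^3$ is taken up to positive multiples. Let $\Gamma_t$ be the solution operator of
$$\dot\phi=\mathsf A\phi:=A\phi-\pi_\xi(\Omega\times\phi),\qquad\phi\cdot\xi=0,$$
where $\pi_\xi$ projects onto the plane orthogonal to $\xi$.

Write $\xi_\parallel=r(\cos\theta,\sin\theta)$, $X=\phi_3$ and $Z=r^{-2}\xi_\parallel^\perp\cdot\phi_\parallel$. A direct computation gives
$$\dot X=-\omega\xi_3r^2|\xi|^{-2}Z,\qquad\dot Z=2\xi_3\dot\theta r^{-2}X.$$
For $r\omega\xi_3\ne0$, this is the equation
$$(p\dot X)^\cdot+qX=0,\qquad p=E+r^{-2},\quad q=2\omega\dot\theta r^{-2},\quad E=\xi_3^{-2}.\tag{B.1}$$

Let $\Sigma=\{|\psi|=1-b\}\times S^2$ be the set over the separatrices. Every orbit in $\mathcal Y=\{u\cdot\xi=0\}\setminus\Sigma$ is periodic, with the period of its streamline ($2\pi/\sqrt b$ at the centers). Its Floquet exponents $\pm\mu$ vary continuously. If $\omega\xi_3=0$ then $\mu=0$. If $r=0$, then $\Gamma_t$ is conjugate to the tangent flow. So orbits with $\mu>\sqrt b$ obey (B.1).

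**Lemma B.1.** *For small $b$, the following hold.*

*(i) For every $\sigma'>\sqrt b$, we have $\|\Gamma_t\|\le Ce^{\sigma'|t|}$ on $\Sigma$.*

*(ii) Some orbit in $\mathcal Y$ over a nontrivial streamline has $\mu>\sqrt b$.*

*(iii) On every orbit in $\mathcal Y$ with $\mu>\sqrt b$, the Floquet multipliers are positive. Moreover, the real decaying solution has $\omega\phi_1\phi_2>0$ at the "axis points", where $\sin x_1=\xi_1=0$.*

*Proof of (i).* The ergodic measures on $\Sigma$ are point masses over the saddles, with $\xi$ either vertical or horizontal. There $\mathsf A$ acts as $A^T$ or as $A$, so its exponents lie in $[-\sqrt b,\sqrt b]$. The uniform growth rate of a continuous cocycle over a compact set is the supremum of its exponents over ergodic measures [S].

*Proof of (ii).* On a closed streamline around a center, start at an axis point and let $\tau$ be the quarter period. Then $p$ and $q$ are even about $0$ and about $\tau$. Let $(m_{ij})$ be the transfer matrix for $(X,p\dot X)$ over $[0,\tau]$. The transfer matrix over $[0,2\tau]$ is
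$$\begin{pmatrix}\mathsf t&2m_{12}m_{22}\\2m_{11}m_{21}&\mathsf t\end{pmatrix},\qquad\mathsf t=2m_{11}m_{22}-1=1+2m_{12}m_{21}.\tag{B.2}$$

At the center use the variable $s=\sqrt b\,t\in[0,\pi/2]$, and take $r^2=\cos^2s+b\sin^2s$. Then (B.1) reads
$$(pX')'+2(1+b)r^{-4}X=0.$$
We have $\int r^{-4}\ge cb^{-3/2}$ and $\int(\frac\pi2-s)r^{-4}\le C/b$. Take $E=R/b$ with $R$ a large constant, so that $R/b\le p\le(R+1)/b$. The associated Volterra operator then has norm at most $1/4$.

It follows that $m_{21}\le-cb^{-3/2}$ and $m_{12}\ge cb$ in the variable $s$. So $\mathsf t\to-\infty$ as $b\to0$, and $\mu/\sqrt b\to\infty$. By continuity, (ii) holds on nearby streamlines.

*Proof of (iii).* At an axis point, $\omega\phi_1\phi_2=-\xi_3^2pX\dot X$. So we must show that $X\dot X<0$ there. Take $\xi_\parallel=\nabla\psi$, so that $r=|u|$. Put $\varsigma=\cos x_2-b\cos x_1$. The function
$$X_0=u_1^2-u_2^2=1-b^2-\psi\varsigma$$
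satisfies $X_0=-r^2\cos2\theta$ and $r^{-2}\dot X_0=-\psi\sin2\theta$. It therefore solves (B.1) with $E=0$.

*Open streamlines, $|\psi|<1-b$.* Here $X_0>0$. Let $X$ be the decaying solution, and let $t=0$ be an axis point or a zero of $X$. Then
$$-pX\dot X(0)=\int_0^\infty(p\dot X^2-qX^2)=\int_0^\infty\Big(E\dot X^2+r^{-2}X_0^2\big((X/X_0)^\cdot\big)^2\Big)>0.$$
So $X$ has no zeros, and both claims follow.

*Closed streamlines.* The multipliers are squares of those of (B.2), hence positive. By symmetry take $\psi>1-b$, and use $\varsigma\in[\psi-2b,\psi+2b]$ as an increasing variable on $[0,\tau]$. Then
$$(r^2)'=-\varsigma,\qquad X_0'=-\psi,\qquad q=\psi N/r^4,\quad\text{where }N=\psi r^2-\varsigma X_0,\quad N'=-X_0.$$
The function $X_0$ has exactly one zero. Let $r_*$ be the value of $r$ there. Integrating,
$$N=\psi r_*^2+\frac{X_0^2}{2\psi}>0,\qquad r^2=r_*^2+\frac{\varsigma X_0}\psi+\frac{X_0^2}{2\psi^2}.$$
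Using $X_0\le4b\psi$ and $|X_0|\le r^2$, we get
$$(\log q)'=\frac{r_*^2(2\psi\varsigma-X_0)-X_0^3/(2\psi^2)}{Nr^2}\ge-\frac1\psi.$$
Also $p$ is increasing. So $X^2+(p\dot X)^2/(pq)$ grows by at most a factor $e^{4b/\psi}$ on $[0,\tau]$, which gives $|m_{11}|\le2$.

In the coordinates $(\sqrt b\,x_1,x_2)$, the angular speed of the flow is at most $\sqrt b$. So $2\tau\ge\pi/\sqrt b$. Hence $\mu>\sqrt b$ forces $|\mathsf t|>\cosh\pi>11$, and then $|m_{22}|>2$.

The Prüfer angle $\vartheta$, defined by $\tan\vartheta=X/(p\dot X)$, satisfies $\dot\vartheta=p^{-1}\cos^2\vartheta+q\sin^2\vartheta>0$. For $X_0$ it runs from $\pi/2$ to $3\pi/2$. By comparison, the angle of the first column of $(m_{ij})$ ends in $(\pi/2,3\pi/2)$, so $m_{21}<0$. The angle of the second column ends below $3\pi/2$. If $m_{22}>0$, this angle would stay below $\pi/2$. Then $p\dot X$ would decrease and $m_{22}<1$, a contradiction. So $m_{22}<0$.

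The contracting eigenvector of (B.2) has slope of sign
$$-\operatorname{sgn}(m_{11}m_{21}\mathsf t)=-\operatorname{sgn}(m_{21}m_{22})=-1,$$
as required. This slope cannot vanish when $|\mathsf t|>1$, so the conclusion extends to the centers by continuity. ∎

### B.2 From a Floquet exponent to an eigenvalue

Let $\sigma>\sqrt b$ be the exponent from Lemma B.1(ii). We follow the idea of spectral points of definite type [LMM].

*Step 1: a symmetry.* On $H_k$ with the $L^2$ norm,
$$\mathcal L^*\phi=u\cdot\nabla\phi-A\phi+\mathcal J\phi,\qquad\mathcal J\phi=\mathsf P(\Omega\times\phi).$$
The flow of $u$ preserves $\Omega$ and volume, and $\mathcal J$ is skew. So $\mathcal L^*$ is skew for the form $\langle\mathcal J\cdot,\cdot\rangle$.

Let $\mathsf r$ be the reflection $x_1\mapsto-x_1$, and put $\mathcal R\phi=\mathsf r\phi\circ\mathsf r$. Since $\mathcal Ru=-u$, the operator $\mathcal R$ anticommutes with $\mathcal L^*$ and with $\mathcal J$. Hence $\mathcal L^*$ is symmetric for the bounded Hermitian form $Q(\phi)=\langle\mathcal J\mathcal R\phi,\phi\rangle$. In particular, for $\lambda\in\mathbb C$,
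$$|\operatorname{Im}\lambda|\,|Q(\phi)|\le C\|(\mathcal L^*-\lambda)\phi\|\|\phi\|.\tag{B.3}$$

*Step 2: definiteness.* We claim that, uniformly for large $k$,
$$\|\phi\|^2\le C\big(|Q(\phi)|+\|(\mathcal L^*-\sigma)\phi\|^2\big).\tag{B.4}$$
Otherwise there are unit vectors $\phi_j\in H_{k_j}$, with $k_j\to\infty$, such that $Q(\phi_j)\to0$ and
$$u\cdot\nabla\phi_j=(\sigma+\operatorname{Op}\mathsf A)\phi_j+o(1).$$
As fields on the three-dimensional box, the $\phi_j$ tend weakly to zero. A subsequence therefore has a matrix-valued defect measure $\mathfrak M$ on $\mathbb T^2\times S^2$ [G]. This means that $\langle\operatorname{Op}(\mathsf s)\phi_j,\phi_j\rangle\to\int\operatorname{tr}(\mathsf s\,d\mathfrak M)$ for $z$-independent symbols $\mathsf s$ of order zero.

The measure is carried by $\{u\cdot\xi=0\}$, and its range is orthogonal to $\xi$. Commuting $u\cdot\nabla$ with $\operatorname{Op}(\mathsf s)$ gives the transport equation for $\mathfrak M$, and hence
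$$\int\operatorname{tr}(\Gamma_t\,d\mathfrak M\,\Gamma_t^*)=e^{-2\sigma t}\qquad\text{for all }t\in\mathbb R.$$
By Fatou's lemma, at almost every point the vectors $\phi$ in the range satisfy $\liminf e^{\sigma t}|\Gamma_t\phi|<\infty$, both as $t\to+\infty$ and as $t\to-\infty$.

By Lemma B.1(i), $\mathfrak M$ is therefore carried by $\mathcal Z=\{\mu=\sigma\}\subset\mathcal Y$, and its range is the decaying direction. The set $\mathcal Z$ is compact, because the bound in (i) for one large $t$ extends to an invariant neighborhood of $\Sigma$. The multipliers on $\mathcal Z$ are positive. So there is a continuous, real, nonvanishing section $\mathsf e$ on $\mathcal Z$ with $\Gamma_t\mathsf e=e^{-\sigma t}\,\mathsf e\circ\Phi_t$.

Given $\epsilon>0$, choose a uniformly bounded smooth column symbol $\tilde{\mathsf e}$ and a smooth row symbol $\mathsf e^\dagger$, the latter vanishing on a fixed neighborhood of $\Sigma$, such that on $\mathcal Z$
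$$|\tilde{\mathsf e}-\mathsf e|+|\mathsf e^\dagger\mathsf e-1|+\big|\partial_t\big((\mathsf e^\dagger\mathsf e)\circ\Phi_t\big)\big|\le\epsilon.$$
The last bound is achieved by replacing a first approximation $\mathsf e^\dagger$ with $\int_0^1e^{\sigma t}(\mathsf e^\dagger\circ\Phi_t)\Gamma_t\,dt$. The scalars $f_j=\operatorname{Op}(\mathsf e^\dagger)\phi_j$ then satisfy
$$\limsup\big(\|\phi_j-\operatorname{Op}(\tilde{\mathsf e})f_j\|+\|u\cdot\nabla f_j\|\big)\le C\epsilon.$$

The streamlines in the support of $f_j$ are $\mathsf r$-invariant and have bounded period. So $\limsup\|f_j\circ\mathsf r-f_j\|\le C\epsilon$. Let $\mathsf e^{\mathsf r}(x,\xi)=\mathsf r\,\mathsf e(\mathsf rx,\mathsf r\xi)$. Sending $\epsilon\to0$, we get
$$\lim Q(\phi_j)=\int_{\mathcal Z}|\mathsf e|^{-2}(\Omega\times\mathsf e^{\mathsf r})\cdot\mathsf e\ \,d(\operatorname{tr}\mathfrak M).$$
The integrand never vanishes, since $\mathsf e^{\mathsf r}$ spans the growing direction and $\Omega\cdot\xi\ne0$. At axis points it equals $-2\omega\mathsf e_1\mathsf e_2/|\mathsf e|^2$, which is negative by Lemma B.1(iii). Every orbit contains an axis point, so the limit is negative. This contradiction proves (B.4).

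*Step 3: conclusion.* Estimate (B.4) persists with $\sigma$ replaced by any $\lambda$ in a disc $|\lambda-\sigma|\le\delta$, where $\delta<\sigma-\sqrt b$ is independent of $k$. Suppose this disc contains no spectrum of $\mathcal L^*$. Then (B.3) gives $\|(\mathcal L^*-\lambda)^{-1}\|\le C/|\operatorname{Im}\lambda|$ on it. Multiply by $(\lambda-\sigma)^2-\delta^2$, whose modulus on the boundary circle is $2\delta|\operatorname{Im}\lambda|$. The maximum principle then bounds $(\mathcal L^*-\sigma)^{-1}$ independently of $k$.

On the other hand, the orbit of Lemma B.1(ii) has $\xi=(s\nabla\psi,1)$ for some constant $s$. Extend $\mathsf e$ smoothly off its streamline and consider
$$\mathsf P\big(\chi(\psi)\,\mathsf e(x)\,e^{ik(s\psi+z)}\big),$$
with $\chi$ concentrating on that streamline slowly as $k\to\infty$. These fields satisfy $\|(\mathcal L^*-\sigma)\phi\|=o(\|\phi\|)$. So for all large $k$, the operator $\mathcal L$ has a spectral point $\lambda$ with $\operatorname{Re}\lambda>\sqrt b$.

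In the variables (2.4), the $L^2$ norm of $v$ is equivalent to the norm of $H^{-1}\times L^2\times\mathbb C^2$. The operator $\mathcal N+\mathcal K_U$ maps this space into $L^2\times H^1\times\mathbb C^2$, so it is compact. By the bound on the tangent flow, $\lambda+u\cdot\nabla$ is invertible on both $H^{-1}$ and $L^2$. Hence $\lambda$ is an eigenvalue, and its eigenfunction lies in $X_2\subset X_{4/3}$. ∎
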